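# Navarro's Galois–McKay conjecture for groups with abelian Sylow subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Navarro's Galois–McKay conjecture for every prime $p$ and every finite group with abelian Sylow $p$-subgroups. We also prove the Alperin–McKay–Navarro conjecture and the blockwise Galois Alperin weight conjecture for the blocks of maximal defect of these groups. If the Sylow subgroups are elementary abelian, we prove both for all blocks. The proof counts covers of a cycle of $p$-adic lines that is closed up by a Galois automorphism.

## 1. Introduction

Fix a prime $p$. Let $\mathcal H$ be the group of automorphisms of $\mathbb Q^{\rm ab}$ that act on the $p'$-roots of unity as an integral power of $\xi\mapsto\xi^p$. Navarro [N1] conjectured that, for every finite group $G$, each $\sigma\in\mathcal H$ has equally many fixed points on the following pairs of sets.

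- **Galois–McKay:** $\mathrm{Irr}_{p'}(G)$ and $\mathrm{Irr}_{p'}(N_G(P))$, where $P$ is a Sylow $p$-subgroup.
- **Alperin–McKay–Navarro:** the height zero characters of a $p$-block $B$, and those of its Brauer correspondent.
- **Galois Alperin weight:** $\mathrm{IBr}(B)$ and the set $\mathrm{Alp}(B)$ of conjugacy classes of $B$-weights.

**Previous results.** These conjectures have been reduced to conditions on simple groups by Navarro–Späth–Vallejo [NSV], Chen [Ch] and Feng–Fu–Zhou [FFZ], respectively. The last two reductions build on Fu's Galois-equivariant bijection above the Dade–Glauberman–Nagao correspondence [Fu].

All three conjectures hold for $p$-solvable groups [Tu]. Ruhstorfer and Schaeffer Fry proved Galois–McKay for $p=2$ [RS1], and for all $p$ when $\sigma$ has $p$-power order and fixes the $p'$-roots of unity [RS2]. The Alperin–McKay–Navarro conjecture is known for cyclic and Klein four defect groups and for some particular families; see the introduction of [Ch]. The block-free Galois weight conjecture is known for $p=2$ and abelian Sylow subgroups [FFZ]. The numerical weight conjecture, which is the case $\sigma=1$, was recently proved for all blocks [OA]. To my knowledge, for odd $p$ all three Galois conjectures were open for groups with abelian Sylow subgroups.

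**New results.** A *twist* of $G$ is a pair $\tau=(q,\alpha)$, where

- $q$ is an integer prime to $|G|$ and congruent to a power of $p$ modulo $|G|_{p'}$, and
- $\alpha\in\mathrm{Aut}(G)$ has order prime to $p$.

Put $\tau(g)=\alpha(g)^q$. Then $\tau$ acts on subgroups, and it acts on their ordinary and Brauer characters by $\chi\mapsto\chi\circ\tau^{-1}$. The twists with $\alpha=1$ give the action of $\mathcal H$.

**Theorem A.** *Let $G$ have abelian Sylow $p$-subgroups. Let $B$ be a $p$-block with defect group $D$, and let $b$ be its Brauer correspondent in $N_G(D)$. Assume that $D$ is a Sylow subgroup, or that the Sylow $p$-subgroups are elementary abelian. Then for every twist $\tau=(q,\alpha)$ with $\alpha(D)=D$,*
$$|\mathrm{Irr}(B)^\tau|=|\mathrm{Irr}(b)^\tau|,\qquad |\mathrm{IBr}(B)^\tau|=|\mathrm{IBr}(b)^\tau|=|\mathrm{Alp}(B)^\tau|.$$

**Corollary B.** *Let $G$ have abelian Sylow $p$-subgroups.*

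1. *The Galois–McKay conjecture holds for $G$.*
2. *The Alperin–McKay–Navarro and Galois Alperin weight conjectures hold for all blocks $B$ of maximal defect. If the Sylow subgroups are elementary abelian, they hold for all blocks.*
3. *For the blocks in (2), there is a bijection $\mathrm{IBr}(B)\to\mathrm{Alp}(B)$ that is equivariant for the stabilizer $\mathcal H_B$.*

*Proof.* By Kessar–Malle [KM], all characters in blocks with abelian defect groups have height zero. So Theorem A gives (2), and summing over the blocks of maximal defect gives (1). In (3), $\mathcal H_B$ acts through a cyclic group, so fixed-point counts determine the action. ∎

The proof of Theorem A does not use the classification of finite simple groups. It does not cover nonabelian Sylow subgroups. For ordinary characters it gives Navarro's original fixed-point statement, not the stronger existence of an $\mathcal H$-equivariant bijection.

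**Method.** The overall strategy comes from [OA], although no theorem of that paper is used. There, a Knörr–Robinson alternating sum [KR] is written as a $p$-adic limit of counts of covers with $p$-singular inertia. Small Galois orbits are then excluded by placing generic branch points on a genus one curve of large index.

In our problem the commutator $ygy^{-1}g^{-1}$ is replaced by $yg^qy^{-1}g^{-1}$, and the genus one curve is no longer available. We use instead a cycle of lines, with one node glued by a $p$-adic Galois automorphism. The main new step is that certain wild ramification data do not change when the branch points are pulled apart (§§3–4). When the points are far apart, we can rotate the cycle. When they are close together and generic, we can control Galois orbits (§5). Comparing the two configurations proves the theorem (§6).

## 2. Reduction to a congruence

From now on $G$ has abelian Sylow $p$-subgroups. Thus
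$$N_G(Q)/C_G(Q)\text{ is a $p'$-group for every $p$-subgroup }Q. \tag{1}$$
Characters take values in $\mathbb C_p$, whose valuation ring we denote by $\mathcal O$. Fix a twist $\tau=(q,\alpha)$ and put $\tilde G=G\rtimes\langle\alpha\rangle$.

A *chain* $c$ is a sequence $1=P_0<\dots<P_m$ of $p$-subgroups of $G$. Write $|c|=m$, and let $G_c$ be its stabilizer.

**The involution $\iota_Q$.** Let $Q\neq1$ be a $p$-subgroup that normalizes $c$, and let $i$ be maximal with $Q\not\le P_i$. Delete $P_iQ$ from $c$ if it occurs, and insert it otherwise. This is an involution $\iota_Q$ on the chains normalized by $Q$. It changes the parity of $|c|$, is compatible with automorphisms, and preserves the stabilizer in $N_G(Q)$.

**Theorem C.** *Let $p^a>1$ be the exponent of a Sylow $p$-subgroup. Let $\kappa:G\to\mathcal O$ be a $\tau$-invariant class function supported on elements of order divisible by $p^a$. For $\chi\in\mathrm{Irr}(G_c)$ put $\omega_\chi(\kappa)=\sum_{g\in G_c}\kappa(g)\chi(g)/\chi(1)$. Let*
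$$S_n=\sum_{(c,\chi)}(-1)^{|c|}\,\omega_\chi(\kappa)^n,$$
*where the sum is over the $\tau$-fixed $G$-orbits of such pairs. Then $S_{p^N}\to0$ in $\mathbb C_p$ as $N\to\infty$.*

In this section we deduce Theorem A from Theorem C. We use three consequences of standard block theory [N2]. We regard the character in a weight $(Q,\varphi)$ as a Brauer character of $N_G(Q)$.

**(B1)** *Let $Q$ be a $p$-subgroup and $C_G(Q)\le H\le N_G(Q)$. Then $H$ contains a Sylow $p$-subgroup of $G$. Every block $B'$ of $H$ induces to $G$, and $B'$ and $B'^G$ have a common defect group.*

For the last assertion, a defect group $D'$ of $B'$ contains $Q$, and $B'$ is induced from a block $e$ of $C_G(D')$ with defect group $D'$. Take a maximal Brauer pair $(D,e_D)$ of $G$ containing $(D',e)$. As $D$ is abelian, it lies in a defect group of $e$. So $D=D'$.

**(B2)** *Let $Q$ be a normal $p$-subgroup of $G$, and let $B$ have defect group $D$. Then every block of $G/Q$ dominated by $B$ has defect group $D/Q$.*

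This follows by passing to $C_G(Q)$, which has $p'$-index and in which $Q$ is central. Applied to normalizers, (B2) shows that $\mathrm{Alp}(B)$ consists of the pairs $(D,\varphi)$ with $\varphi\in\mathrm{IBr}(b)$.

**(B3)** *If $\tau$ fixes $B$, then $|\mathrm{Irr}(B)^\tau|$ is the number of $\tau$-fixed classes of pairs $(u,\varphi)$, where $u$ is a $p$-element and $\varphi\in\mathrm{IBr}(C_G(u))$ lies in a block inducing to $B$.*

Indeed, by Brauer's second main theorem, the generalized decomposition maps give a $\tau$-equivariant isomorphism between the two permutation modules.

*Proof of Theorem A, assuming Theorem C.* If $\tau$ does not fix $B$, all the numbers vanish. So assume that it does.

We first prove $|\mathrm{IBr}(B)^\tau|=|\mathrm{Alp}(B)^\tau|$ by induction on $|G|$, without requiring $\alpha(D)=D$. This assertion depends on $q$ only modulo $|G|_{p'}$, so we may take $q\equiv1\pmod{|G|_p}$. It is clear if $D=1$. If $O_p(G)\ne1$, both sets are disjoint unions of the corresponding sets for the blocks of $G/O_p(G)$ dominated by $B$. By (B2), induction applies to these blocks. So assume $D\neq1=O_p(G)$.

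For $\mathsf X\in\{\mathrm{Irr},\mathrm{IBr},\mathrm{Alp}\}$, consider the pairs $(c,x)$ with $x\in \mathsf X(B')$ for some block $B'$ of $G_c$ inducing to $B$. Let $\Sigma(\mathsf X)$ be the sum of $(-1)^{|c|}$ over the $\tau$-fixed $G$-orbits of such pairs.

A chain $c$ contributes only if some $y$ in the coset $G\alpha\subseteq\tilde G$ fixes it. We may replace $y$ by its $p'$-part. The contribution of $c$ then counts fixed points of the twist $(q,y)$ of $G_c$. Since $G_c<G$ when $|c|>0$, induction and (B1) give
$$\Sigma(\mathrm{IBr})-\Sigma(\mathrm{Alp})=|\mathrm{IBr}(B)^\tau|-|\mathrm{Alp}(B)^\tau| .$$

The weights $(Q,\varphi)$ occurring in $\Sigma(\mathrm{Alp})$ have $Q\neq1$. Applying $\iota_Q$ to $c$ shows that $\Sigma(\mathrm{Alp})=0$. Next expand $\Sigma(\mathrm{Irr})$ using (B3), and cancel the terms with $u\ne1$ using $\iota_{\langle u\rangle}$. This gives $\Sigma(\mathrm{Irr})=\Sigma(\mathrm{IBr})$. It remains to show that $\Sigma(\mathrm{Irr})=0$.

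If $a=1$, let $X$ be the set of elements of order $p$ in $G$. Otherwise $D$ is Sylow, and we let $X$ be the $\tilde G$-class of an element of order $p^a$. In both cases $X$ is $\tau$-invariant and $p\nmid|X\cap D|$. In the second case this uses Burnside's fusion theorem.

Let $X^+$ be the sum of the elements of $X$. The modular central character of $B$ takes the value $|X\cap D|$ on $X^+$. To see this, evaluate it on a root of $B$ in $C_G(D)$, whose characters vanish on the $p$-elements outside the central subgroup $D$.

Let $e_B$ be the block idempotent, and define $\kappa$ by
$$\sum_g\kappa(g)g=|X\cap D|^{-1}e_BX^+.$$
This function is $\tau$-invariant. By block orthogonality it is supported on elements whose $p$-part lies in $X$. Modulo the maximal ideal of $\mathcal O$, the number $\omega_\chi(\kappa)$ is $1$ if the block of $\chi$ induces to $B$, and is $0$ otherwise. Hence $S_{p^N}\to\Sigma(\mathrm{Irr})$, and Theorem C completes the induction.

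Now let $q$ be arbitrary again. Suppose the class of a $p$-element $u$ is $\tau$-fixed, and choose $y\in G\alpha$ with $yu^qy^{-1}=u$. By (1), the $p$-part of $y$ lies in $C_G(u)$, so we may take $y$ of $p'$-order. By (B1), the result just proved applies to the blocks of $C_G(u)$ inducing to $B$, with the twist $(q,y)$.

By (B3), then, $|\mathrm{Irr}(B)^\tau|$ counts the $\tau$-fixed classes of triples $(u,Q,\varphi)$, where $(Q,\varphi)$ is a weight of $C_G(u)$ whose block induces to $B$. By (B1) and (B2), $Q$ is conjugate to $D$ and contains $u$. Put $N=N_G(D)$. We are thus counting the $\tau$-fixed $N$-classes of pairs $(u,\varphi)$, with $u\in D$ and with $\varphi\in\mathrm{IBr}(C_N(u))$ in a block inducing to $b$. By (B3) for $b$, this number is $|\mathrm{Irr}(b)^\tau|$. ∎

## 3. A maximum principle for ramification

The rest of the paper proves Theorem C. We normalize $|p|=1/p$, take logarithms to base $p$, and put
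$$R=p^{-a-1/(p-1)}.$$
We work with Berkovich spaces over a complete algebraically closed field $\Omega\supseteq\mathbb C_p$. Besides GAGA and Riemann's existence theorem, we use the following standard facts [Be, BPR].

**(S1)** In a family of affinoids, a section of a finite étale cover over one fibre extends to a neighbourhood of that fibre. For a geometric fibre, one uses an étale neighbourhood in the base.

**(S2)** A connected étale Galois cover of $p'$-degree of a closed annulus with coordinate $T$ is given by a root of $T$. Such covers of an affinoid curve with smooth reduction come from étale covers of the reduction. In particular, they do not change when $\Omega$ is enlarged.

**(S3)** Let $z,z_1$ lie in the same component of the interior of a smooth affinoid curve, with $z_1$ of type 2. There is $0<\delta<1$ such that $|f(z)|\le|f(z_1)|^\delta\|f\|^{1-\delta}$ for all analytic functions $f$. This is Harnack's inequality on a skeleton, applied to the nonnegative superharmonic function $\log(\|f\|/|f|)$.

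A *$G$-cover* $Y\to X$ of smooth curves is a finite map that is a $G$-torsor outside finitely many points. It need not be connected. A *system* over a subspace $X'\subseteq X$ is a locally constant function $\mathbf E$ from $Y|_{X'}$ to the set of $p$-subgroups of $G$, such that $\mathbf E(gy)=g\mathbf E(y)g^{-1}$. If $X'$ is connected, systems correspond to the $p$-subgroups normalized by the stabilizer of one component of $Y|_{X'}$.

Call a $\mathbb C_p$-linear derivation $\partial$ of a complete field $F\supseteq\mathbb C_p$ *rational* if $|\partial^kx/k!|\le|x|$ for all $x$ and $k$, and $\partial u=1$ for some $u$ with $|u|=1$. For $x$ in a finite extension of $F$, let $\rho(x)$ be the minimum of $1$ and the radius of convergence of $\sum_k\partial^k(x)t^k/k!$.

**Lemma 1.** *Let $\partial$ be rational on $F$. Let $F'/F$ be finite Galois, with wild inertia group $Q$ of order $p^m$.*

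1. *The derivation $\partial$ is rational on $F'^Q$. In particular $\rho=1$ there.*
2. *We have $\rho\ge p^{-2m}$ on $F'$.*
3. *If $Q$ is abelian of exponent dividing $p^a$, then $\rho\ge R$ on $F'$.*

*Proof.* Part (1) holds because rational derivations stay rational on tame extensions [KX, §1.4].

Suppose $\rho\ge s$ on some field. The Taylor series of a nonzero element $x$ is invertible on $|t|<s$. It therefore equals $x(1+v(t))$ with $|v(t)|\le|t|/s$. The binomial series $(1+v)^{1/p^j}$ converges for $|v|<p^{-j-1/(p-1)}$. Hence $\rho(x^{1/p^j})\ge sp^{-j-1/(p-1)}$. Now apply Kummer theory to a tower of extensions of degree $p$ for (2), and directly to $F'/F'^Q$ for (3). ∎

Let $\Delta$ be the open disc $|t|<1$.

**Lemma 2.** *Every étale $G$-cover of $\Delta$ splits over $|t|<R$.*

*Proof.* Take $s<1$ in $|\Omega^\times|$, and a function $w$ on the part of the cover above $|t|\le s$. The derivatives of $w$ attain their maxima above the Gauss point of this disc. The wild inertia groups there are $p$-subgroups of $G$. By Lemma 1(3), the Taylor series of $w$ at any point above $0$ converges on $|t|<sR$. So the formal section through that point converges there too. Let $s\to1$. ∎

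For a point $y$ above $0$, let $A_y\le G$ be the stabilizer of the component containing $y$ over the *closed* disc $|t|\le R$. Thus $A_y\le H$ if and only if the section of $Y/H$ through the image of $y$ extends over that closed disc. It then extends over a slightly larger disc.

**Lemma 3.** *Let $\mathcal Y\to\Delta\times Z$ be a finite étale $G$-torsor. For $y$ above $\{0\}\times Z$, define $A_y$ using the geometric fibre.*

1. *Every $y$ has a neighbourhood in which $A_{y'}\le A_y$.*
2. *If $Z$ is a smooth curve without boundary, then $A_y$ is locally constant.*

*Proof.* Replace $Z$ by the part of $\mathcal Y$ above $\{0\}\times Z$, so that there is a section $y(z)$. For $H\le G$, the set $Z_H=\{z:A_{y(z)}\le H\}$ is open by (S1). This proves (1).

For (2), we show that $Z_H$ is also closed. Let $z$ be in its closure, and let $Z_1$ be an affinoid neighbourhood of $z$. Choose $z_1\in Z_H$ of type 2, in the same component of the interior of $Z_1$ as $z$.

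Fix $R<s<1$. Take a function on $\mathcal Y/H$ over $\{|t|\le s\}\times Z_1$, and expand it along the section as $\sum w_kt^k$, with $w_k$ analytic on $Z_1$. Lemma 2, applied at the finitely many Shilov points of $Z_1$, gives
$$\limsup\|w_k\|^{1/k}\le R^{-1}.$$
Since $z_1\in Z_H$, we have $\limsup|w_k(z_1)|^{1/k}<R^{-1}$. By (S3), the same strict inequality holds at $z$. Hence $z\in Z_H$. ∎

A *marked line* is $\mathbb G_{m,\Omega}$, with coordinate $T$ and with marks $x_1,\dots,x_k$ satisfying $|x_1|<\dots<|x_k|$. Let $C_i$ be the circle $|T|=|x_i|$. A *cover* of a marked line is an algebraic $G$-cover that is étale off the marks. It is *full* if the inertia groups at all marks have order divisible by $p^a$. We fix compatible roots of unity, so that inertia groups have distinguished generators.

Let $Y$ be a full cover. For $y$ above $x_i$, let $E_y$ be the subgroup of order $p$ in the inertia group of $y$. For $y$ above $C_i\setminus\{x_i\}$, define $A_y$ using the disc
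$$t\mapsto T(y)+(T(y)-x_i)t.$$

**Lemma 4.**

1. *If $\eta$ lies above the Gauss point of $C_i$, then $A_\eta$ is a $p$-group normalized by the stabilizer of $\eta$.*
2. *For each $y$ above $x_i$, there is such an $\eta$ in the same component of $Y|_{C_i}$ with $E_y\le A_\eta$.*
3. *The order $|A_y|$ is constant over some affinoid $U_i\subseteq C_i\setminus\{x_i\}$ obtained from $C_i$ by removing finitely many residue discs.*

*Proof.* (1) By Lemma 1(1), $A_\eta$ lies in the wild inertia group at $\eta$. Also $A_{g\eta}=gA_\eta g^{-1}$.

(2) Near $y$, the cover is given by $(T-x_i)^{1/e}$ with $e_p=p^a$. The series $(1+t)^{1/e}$ has radius of convergence exactly $R$, while $(1+t)^{p/e}$ has larger radius. So $A_{y'}=E_y$ for $y'$ near $y$.

Apply Lemma 3(2) with $Z$ the punctured residue disc of $x_i$. It shows that $A_{y'}=E_y$ on a whole component of $Y|_Z$. Now apply Lemma 3(1) at a point $\eta$ in the closure of that component.

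(3) Over $C_i$ minus the residue disc of $x_i$, the direct image of the structure sheaf of $Y$ is a module with connection. Exactly $|G|/|A_y|$ of its radii of convergence exceed $R$. By Pulita's theorem [Pu], the radii of a connection on an affinoid of the affine line factor through the retraction onto a finite graph. Such a graph meets only finitely many residue discs. ∎

Over $C_i$, let $\mathbf E_i$ assign to each component of $Y|_{C_i}$ the group generated by the $E_y$, for $y$ above $x_i$ in that component. Call the mark $i$ **good** if $\mathbf E_i(\eta)\le A_\eta$ for the points $\eta$ above the Gauss point of $C_i$. In that case $\mathbf E_i$ is a nontrivial system.

A **link** between good marks $i\le j$ is a system over $|x_i|\le|T|\le|x_j|$ that restricts to $\mathbf E_i$ and $\mathbf E_j$. We also allow $i=0$ and $j=\infty$. The region then extends to $0$ or $\infty$, and no condition is imposed at that end.

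## 4. Pulling the marks apart

The unbranched $G$-covers of $\mathbb G_m$ are induced from the Kummer covers $T^{1/e}$. Such a cover, with a chosen point above $T=1$, is determined up to unique isomorphism by its monodromy element in $G$.

A cover $Y$ of a marked line agrees with one unbranched cover near $0$ and with another near $\infty$. A *framing* of $Y$ is a choice of a point above $1$ in each of these two covers. It gives elements $g^0(Y),g^\infty(Y)\in G$. It also gives a value at $0$ or $\infty$ to any system that is defined there.

Framed covers have no automorphisms. With $k$ marks, they correspond to tuples $(g_0,\dots,g_k,y)\in G^{k+2}$. Here $g_1,\dots,g_k$ are inertia generators at the marks, and
$$g^0=g_0,\qquad g^\infty=y^{-1}g_0g_1\cdots g_k\,y. \tag{2}$$
Systems over the whole line correspond to $p$-subgroups $E$ normalized by all the $g_i$. Their values at $0$ and $\infty$ are $E$ and $y^{-1}Ey$.

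The **pattern** of a framed full cover lists, for each of its links, the pair $(i,j)$, the value at $0$ if $i=0$, and the value at $\infty$ if $j=\infty$. The links with $i=j$ record which marks are good.

Fix $1\le m<k$. For $\lambda$ in the punctured open disc $\Lambda=\{0<|\lambda|<|x_{m+1}/x_m|\}$, let $X_\lambda$ be the line with marks
$$x_1,\dots,x_m,\ \lambda^{-1}x_{m+1},\dots,\lambda^{-1}x_k.$$
Use the coordinate $\lambda T$ for framings at $\infty$. The framed full covers of the lines $X_\lambda$ form a Hurwitz family $\mathcal Y$ over a finite étale cover of $\Lambda$. Let $Z$ be a connected component of this base. It is a smooth curve without boundary, and $g^0$, $g^\infty$ and the inertia classes are constant on it. We compactify $\mathcal Y$ to a finite flat cover of $\mathbb P^1\times Z$.

**Proposition 5.** *The pattern is constant on $Z(\Omega)$.*

*Proof.* **Step 1: the groups $A_y$ are constant in the family.** Fix a mark $i$, and rescale the coordinate so that this mark is at $1$. Choose $U_i$ as in Lemma 4(3) for one point of $Z(\Omega)$.

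Given any point of $U_i$, enlarge $\Omega$ to make it rational, and apply Lemma 3(2) along $Z$. This shows that $|A_y|$ is constant over $U_i\times Z$. By Lemma 3(1), $y\mapsto A_y$ is then a system over $U_i\times Z$.

This system descends to a local system $\mathcal A_i$ of finite groups on $U_i\times Z$. By (1), its monodromy group is a $p'$-group. By (S2) and (S1), each point of $Z$ has a connected étale neighbourhood $Z'$ over which every $\mathcal A_i$ is pulled back from $U_i$. Étale maps are open, so it suffices to compare two points $z_0,z_1\in Z'(\Omega)$.

**Step 2: a link extends over the family.** Let $\mathbf E$ be a link from $i$ to $j$ at $z_0$. If $(i,j)=(0,\infty)$, it persists by the monodromy description above. So assume that at least one end is a mark.

At such an end, $\mathbf E$ defines a sub-local system of $\mathcal A_i$ or $\mathcal A_j$. By Step 1, it extends to a system over $U_i\times Z'$ or $U_j\times Z'$ whose value at each $y$ lies in $A_y$. Call these extensions the boundary systems.

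Let $W_z$ be the region from $i$ to $j$ in the fibre at $z$. It is a closed annulus, a circle or a closed disc. Let $Z''$ be the set of $z\in Z'$ for which the boundary systems extend to a system $\mathbf E_z$ over $W_z$. Such an extension is unique. A locally constant function on a compact fibre extends to the nearby fibres. So $Z''$ is open, and the $\mathbf E_z$ form a system over $Z''$.

We claim that $Z''$ is locally the zero set of a collection of analytic functions. Work over an affinoid in $Z'$. A system is a collection of idempotent functions on the cover. The boundary systems extend over $W_z$ exactly when their idempotents extend analytically.

The functions on $\mathcal Y|_W$ form a direct summand of a finite free module over the functions on $W$. Taking coordinates, we are therefore asking that certain analytic functions on $U_i$ and $U_j$ come from one function on $W_z$. By the Mittag-Leffler decomposition, this means that:

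- their polar parts in the removed residue discs vanish, and
- their Laurent coefficients in $T$ on the two circles agree (for a disc, the coefficients of the wrong sign vanish).

These are analytic equations in $z$, which proves the claim. Since $Z''$ is nonempty and open, the identity theorem gives $Z''=Z'$.

**Step 3: the extension is a link.** Suppose that $i$ is a mark. The condition $E_y\le\mathbf E_z(y)$, for all $y$ above this mark, is locally constant in $z$. So it holds at $z_1$. Hence $\mathbf E_i$ at $z_1$ is contained in $\mathbf E_{z_1}$, which is contained in $A_\eta$ above the Gauss point.

Thus $i$ is good at $z_1$, and the order of $\mathbf E_i$ at $z_1$ is at most its order at $z_0$. Exchange $z_0$ and $z_1$, and apply this to the link from $i$ to $i$. The two orders are then equal. The same holds at $j$. So $\mathbf E_{z_1}$ is a link, and its values at $0$ or $\infty$ are those of $\mathbf E$. By symmetry, the patterns agree. ∎

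### Necklaces

Fix $n\geq1$. Let $K$ be the completion of $\mathbb C_p(u_1,\dots,u_n)$ for the Gauss norm, and let $\Omega$ be the completed algebraic closure of $K$.

The group $\mathrm{Gal}(\mathbb Q_p(\zeta_{|G|})/\mathbb Q_p)$ consists exactly of the residue classes $q$ allowed in a twist. Its elements extend to isometric automorphisms of $\Omega$. We can therefore choose such an automorphism $\sigma$ so that transporting a cover by $\sigma$ raises all monodromy generators to the power $q$.

Let $\gamma$ be transport by $\sigma$, followed by twisting the $G$-action by $\alpha$. It takes framed covers of $X$ to framed covers of $\sigma X$. It changes monodromy generators by $\tau$, and the values of systems by $\alpha$. Because $\sigma$ is an isometry, $\gamma$ preserves good marks and links. This is where the condition on $q$ is used.

A *necklace* is a sequence of marked lines $X_1,\dots,X_s$, each with at least one mark and with $n$ marks in total. A *twisted cover* of it is a sequence of framed full covers $Y_1,\dots,Y_s$ such that
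$$g^\infty(Y_\nu)=g^0(Y_{\nu+1})\quad(\nu<s),\qquad g^\infty(Y_s)=\tau(g^0(Y_1)).$$

Put $Y_{\nu+s}=\gamma Y_\nu$, and join consecutive covers by matching their framings. This gives a cover of a doubly infinite string of lines, with marks numbered by $\mathbb Z$. Systems and links on the string are defined as before, with matching values at the junctions. We attach three invariants to a twisted cover:

- the relation $i\sim j$ on $\mathbb Z$, meaning that there is a link between the marks $i$ and $j$;
- the integer $\mu=\sum(-1)^m$, summed over the chains $1=\mathbf P_0<\dots<\mathbf P_m$ of $\gamma$-invariant systems on the whole string;
- the number $\mathrm{wt}=\prod_{i=1}^n\kappa(g_i)$, where $g_i$ is an inertia generator at mark $i$.

The *type* of the twisted cover is the pair $\mathfrak t=(\mu,\sim)$. It is determined by the patterns of $Y_1,\dots,Y_s$. The relation $\sim$ has period $n$, so $\mathbb Z/n$ acts on types by shifting $\sim$. Put
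$$M(\mathfrak t)=|G|^{-s}\sum_{\text{twisted covers of type }\mathfrak t}\mathrm{wt}.$$

**Proposition 6.** *The number $M(\mathfrak t)$ does not depend on the necklace, and it is constant on $\mathbb Z/n$-orbits of types. Moreover $|G|M(\mathfrak t)\in\mathcal O$, and*
$$S_n=\sum_{\mathfrak t}\mu(\mathfrak t)M(\mathfrak t).$$

*Proof.* Take a line of the necklace with $k\ge2$ marks. By Proposition 5, replacing it with $X_\lambda$ does not change $M(\mathfrak t)$. Let $X'$ be the line with the first $m$ marks. Let $X''$ be the line with the remaining marks, in the coordinate $\lambda T$.

For $|\lambda|$ small, there is a circle between the two groups of marks with the following property. All the finitely many covers of $X'$ are of Kummer form on and outside it, and all those of $X''$ are of Kummer form on and inside it. Fix compatible roots of $\lambda$. Any pair of framed covers with $g^\infty(Y')=g^0(Y'')$ now glues along the circle, and GAGA gives a framed cover of $X_\lambda$.

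Kummer covers have the same components and isomorphisms over a circle as over $\mathbb G_m$. So two pairs give the same cover exactly when they differ by a simultaneous change of the middle framings. There are $|G|^{k+3}$ pairs and $|G|^{k+2}$ framed covers. Hence gluing is surjective and $|G|$-to-one. It preserves inertia groups, good marks and systems.

Thus replacing $X_\lambda$ by the two lines $X',X''$ does not change $M(\mathfrak t)$. Neither does rescaling a line. In this way every necklace reduces to the one with $n$ lines, each marked at $1$.

For that necklace, $(Y_1,\dots,Y_n)\mapsto(Y_2,\dots,Y_n,\gamma Y_1)$ is a bijection on twisted covers. It shifts $\sim$ and preserves $\mu$. It preserves $\mathrm{wt}$ because $\kappa$ is $\tau$-invariant. So $M$ is constant on $\mathbb Z/n$-orbits.

Finally, take a necklace with one line. Then $|G|M(\mathfrak t)\in\mathcal O$. By (2), twisted covers correspond to solutions of
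$$g_0g_1\cdots g_n=y\,g_0^q\,y^{-1},\qquad g_i\in G,\quad y\in G\alpha,$$
with $g_1,\dots,g_n$ of order divisible by $p^a$. We may drop the last condition, since the other solutions have $\mathrm{wt}=0$. The $\gamma$-invariant systems correspond to the $p$-subgroups normalized by $y$ and all the $g_i$.

Interchange the sums over solutions and over chains. A chain $c$ contributes only if some $y_c\in G\alpha$ fixes it. Let $\tau_c=(q,y_c)$ act on $G_c$. By column orthogonality, the total of $\mathrm{wt}$ over the solutions fixing $c$ is
$$\sum_{\chi\in\mathrm{Irr}(G_c)}\omega_\chi(\kappa)^n\sum_{g_0\in G_c}\chi(g_0)\chi(\tau_c(g_0)^{-1})=|G_c|\sum_{\chi\in\mathrm{Irr}(G_c)^{\tau_c}}\omega_\chi(\kappa)^n.$$
Multiplying by $(-1)^{|c|}/|G|$ and summing over $c$ gives $S_n$. ∎

## 5. Covers with generic marks

We now describe annuli by intervals in $r=\log|T|$. Let $L\supseteq\mathbb C_p$ be a complete field with a rational derivation $\partial$, and put $\partial T=0$.

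Let $V$ be a vector bundle of rank $d$ with an action of $\partial$, on an annulus or disc over $L$. Over the Gauss completion $F_r$ of $L(T)$, it has subsidiary radii $p^{-f_1(r)}\le\dots\le p^{-f_d(r)}\le1$. These are the Taylor radii of its composition factors, repeated according to their dimensions. We use two results of Kedlaya and Xiao [KX, §§2.2–2.3].

**(KX1)** Each sum $f_1+\dots+f_i$ is continuous, piecewise affine and convex. Where $f_1>1/(p-1)$, the slopes of $f_1$ lie in $\frac1{d!}\mathbb Z$.

**(KX2)** Suppose that, on an open annulus, $f_1+\dots+f_i$ is affine and $f_i>f_{i+1}$. Then $V$ has a unique $\partial$-stable decomposition $V'\oplus V''$ that separates the first $i$ radii from the others.

**Lemma 7.** *For each $d$ and each rational $0<\ell\le\frac12$, there is a rational $\ell'>0$, depending only on $p,d,\ell$, with the following property.*

*Let $Y$ be an $H$-cover over $L$ of the annulus $|r-r_0|\le\ell$, where $|H|\le d$ and the branch points are $L$-rational. Suppose that one branch point is $x=cu$, where $c\in\mathbb C_p$, $|c|=p^{r_0}$, $|u|=1$ and $\partial u=1$. Suppose that the inertia order at $x$ is divisible by $p$, and that $\partial$ kills the other branch points.*

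*Then over some subinterval of length $\ell'$ there is a nontrivial system $\mathbf W$ that is centralized by the inertia groups at all branch points of that subinterval.*

*Proof.* Let $V$ be the ring of functions on $Y$. It is free over the ring of functions on the annulus.

**Step 1: a lower bound for $f_1$.** Above a branch point $x'$, a completed local ring of $Y$ has the form $L'[[t]]$, with $t^e=\beta(T-x')$ and $\beta\in L'$. If $\partial x'=0$, then $\partial$ preserves this ring. So $\partial$ acts on $V$ away from $x$.

Put $\Phi=(T-x)/c$, so that $\partial\Phi=-1$. The operator $\Theta=-\Phi\partial$ preserves $V$. It acts $L$-linearly on $V/\Phi V$, with eigenvalues $j/e$ for $0\le j<e$. One of these eigenvalues is $1/p$.

Let $\Gamma_k$ be the matrix of $\Phi^k\partial^k/k!=(-1)^k\binom{\Theta}{k}$ on a basis of $V$. Evaluating at $x$ gives
$$|\Gamma_k|_{r_0}\ \ge\ \Big|\binom{1/p}{k}\Big|=\frac{p^k}{|k!|}.$$
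The function $\psi(r)=\limsup\frac1k\log|\Gamma_k|_r$ is convex, and $\psi(r_0)\ge1+\frac1{p-1}$. By convexity, $\psi\ge\psi(r_0)$ on at least one side of $r_0$. We also have
$$f_1(r)=\max\{0,\ \psi(r)-\log|\Phi|_r\},\qquad \log|\Phi|_r\le\tfrac12 .$$
So $f_1>1/(p-1)$ on an open interval of length $\ell$ that does not contain $r_0$.

**Step 2: the system $\mathbf W$.** By Lemma 1(2), $0\le f_1\le2\log d$. By convexity, the slopes of $f_1$ on the middle third of this interval have absolute value at most $6(\log d)/\ell$. They lie in $\frac1{d!}\mathbb Z$ by (KX1). Hence $f_1$ is affine on an open interval $I$ whose length is bounded below in terms of $p,d,\ell$.

If $f_1=\dots=f_j$ on $I$, then $f_{j+1}$ is convex and at most $f_1$. So it either equals $f_1$ on $I$ or is smaller throughout $I$. The last of the $f_j$ is zero, since $\partial1=0$. Therefore $f_1=\dots=f_i>f_{i+1}$ on $I$ for some $i$. Let $V=V'\oplus V''$ be the decomposition given by (KX2).

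The space $V''\otimes F_r$ consists of the elements whose Taylor radius exceeds $p^{-f_1(r)}$. Hence $V''$ is an $H$-stable subalgebra containing all idempotents. It is also a direct summand of $V$. Shrink $I$ slightly to a closed interval. Galois theory on each component of $Y$ then shows that $V''$ is the ring of invariants of a normal subgroup of the stabilizer of that component.

Call this assignment of subgroups $\mathbf W$. It is nontrivial because $V'\ne0$. By Lemma 1(1), it fixes the idempotents and the maximal tame subfields of $V\otimes F_r$. So it lies in the wild inertia groups, and is therefore a system.

**Step 3: inertia groups centralize $\mathbf W$.** Let $x'$ be a branch point in the interior of $I$. As $\partial x'=0$, we may rescale so that $x'=1$. For small $\delta>0$, the function $S=T+T^{-1}-2$ presents the annulus $|r|\le\delta$ as a double cover of the disc $\log|S|\le\delta$. Regard $V'$ as a $\partial$-module of rank $2i$ on this disc. Write $\tilde f_j(s)$ for its functions, where $s=\log|S|$.

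For $0<s\le\delta$, its radii are those of $V'$ at $r=s$ and $r=-s$. So $\sum_j\tilde f_j=2if_1(0)$ there, and $\tilde f_1(0)=f_1(0)$ by continuity.

Both $\sum_j\tilde f_j$ and $\tilde f_1$ are convex, and they are bounded on $(-\infty,\delta]$ by Lemma 1(2). So both are nondecreasing. The sum is constant near $\delta$, hence constant everywhere, and $\tilde f_1\le f_1(0)$ for $s\le0$. It follows that every $\tilde f_j$ equals $f_1(0)>0$ for $s\le0$.

Thus $V'$ has no nonzero section killed by $\partial$ on a small disc around $x'$. The idempotents over that disc are killed by $\partial$, so they lie in $V''$. For a small enough disc, they separate the closed points above $x'$. Hence $\mathbf W$ fixes each of these points. The stabilizer of a closed point centralizes its inertia group, because $L$ contains all roots of unity. A closed subinterval of the interior of $I$ now has the required properties. ∎

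Let $\varepsilon>0$ be rational, and choose $\varpi\in\mathbb C_p$ with $|\varpi|=p^{-\varepsilon}$. The *generic line* is the line with marks
$$x_i=\varpi^{-i}u_i\in K\qquad(1\le i\le n).$$
Its mark $i$ lies at $r=i\varepsilon$.

**Proposition 8.** *There is $\ell_0>0$, depending only on $G$ and $p$, with the following property.*

*Let $h\ge1$ and $n\ge h(\varepsilon^{-1}+2)$. Suppose that a full cover $Y$ of the generic line is defined, together with its $G$-action, over a finite extension $L/K$ with $p^h\nmid[L:K]$. Then there is an interval $I\subseteq[\varepsilon,n\varepsilon]$ of length at least $\ell_0$ such that every mark $i$ in $I$ is good and $\mathbf E_i$ extends to a system over $I$.*

*Proof.* **Step 1: derivations.** By the stability theorem [BGR, §5.3], finite extensions of $K$ have no defect. As the value group is divisible, the residue extension $\tilde L/\tilde K$ has degree $[L:K]$. Its inseparable degree is less than $p^h$, so its module of relative differentials has dimension less than $h$.

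Hence $\tilde L/\overline{\mathbb F}_p$ has a separating transcendence basis containing the residues of all but at most $h-1$ of the $u_i$. Call the omitted indices exceptional. Lift this basis to elements $v_1,\dots,v_n\in L$ that are algebraic over $\mathbb C_p(u_1,\dots,u_n)$, with $v_i=u_i$ for the other indices.

By stability again, $L$ is finite and unramified over the Gauss completion of $\mathbb C_p(v_1,\dots,v_n)$. So each $\partial_j=\partial/\partial v_j$ is rational on $L$, by Lemma 1(1). The bound on $n$ gives an interval of length $1$ in $[\varepsilon,n\varepsilon]$ with no exceptional mark. For marks $i,j$ in this interval, we have $\partial_ju_i=\delta_{ij}$.

**Step 2: enlarging a system.** Start with that interval and the trivial system. At each stage we have an interval, and a system $\mathbf Q$ over it that is defined over $L$ and centralized by the inertia groups at the marks. Stop if $\mathbf Q$ contains the Sylow $p$-subgroups of the inertia groups at all marks in the middle third of the interval.

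Otherwise, choose a mark $j$ in the middle third at which this fails. Let $Q$ be a value of $\mathbf Q$. The part of $Y$ on which $\mathbf Q=Q$, divided by $Q$, is an $N_G(Q)/Q$-cover. Apply Lemma 7 to it, with $\partial=\partial_j$.

The preimage of $\mathbf W$ defines a system $\mathbf Q'>\mathbf Q$ over a smaller interval. Each inertia group there acts trivially on $\mathbf Q$ and on $\mathbf Q'/\mathbf Q$. So it acts on $\mathbf Q'$ through a $p$-group, and hence trivially by (1).

This process stops after at most $\log|G|$ steps. Let $I$ be the middle third of the last interval. Its length is at least some $\ell_0>0$ that depends only on $G$ and $p$.

**Step 3: the marks in $I$ are good.** Work over $\Omega$. Let $Y^\circ$ be a component of $Y|_I$, with stabilizer $J$, and let $Q$ be the value of $\mathbf Q$ on it. The cover $Y^\circ/C_J(Q)$ of the annulus is connected, étale, and Galois of $p'$-degree. By (S2), it has only one point above the Gauss point of each circle $C_i$ in $I$. So for $\eta\in Y^\circ$ above such a point, the stabilizer $J_\eta$ has the same image in $\mathrm{Aut}(Q)$ as $J$.

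Take $y\in Y^\circ$ above $x_i$, and choose $\eta$ as in Lemma 4(2). Then $E_y\le Q\cap A_\eta$, and every $J$-conjugate of $E_y$ is a $J_\eta$-conjugate. These conjugates therefore generate $\mathbf E_i(\eta)$ and lie in $A_\eta$. So $i$ is good and $J$ normalizes $\mathbf E_i(\eta)$, as required. ∎

## 6. Proof of Theorem C

Fix $h\ge1$, and let $d$ be the number of subgroups of $G$. Choose a rational $\varepsilon>0$ with $(d+2)p^h\varepsilon\le\ell_0$. Let $n$ be any power of $p$ with $n\ge p^h$ and $n\ge h(\varepsilon^{-1}+2)$. We shall prove that
$$|G|\,S_n\in p^h\mathcal O. \tag{3}$$
Since $h$ is arbitrary, this proves the theorem.

By Proposition 6, the types whose $\mathbb Z/n$-orbit has length at least $p^h$ contribute an element of $p^h\mathcal O$ to $|G|S_n$. Every other type $\mathfrak t$ is invariant under the shift by $p^h$. For such a type, we show that either $|G|M(\mathfrak t)\in p^h\mathcal O$ or $\mu(\mathfrak t)=0$.

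Compute $M(\mathfrak t)$ on the necklace that consists of the generic line alone. Its twisted covers are the framed full covers with $g^\infty=\tau(g^0)$. They are defined over $\overline K$.

The group $\mathrm{Gal}(\overline K/K)$ acts by isometries, and it fixes the marks and the roots of unity. So it permutes these covers, preserving $\mathrm{wt}$ and patterns, and hence types. If every orbit of type $\mathfrak t$ has length divisible by $p^h$, then $|G|M(\mathfrak t)\in p^h\mathcal O$.

Otherwise, some cover $Y$ of type $\mathfrak t$ has stabilizer $\mathrm{Gal}(\overline K/L)$ with $p^h\nmid[L:K]$. A framed cover has no automorphisms, so $Y$ descends to $L$. Let $I$ be the interval given by Proposition 8. It contains at least $d+1$ marks whose indices are divisible by $p^h$, and there are at most $d$ systems over $I$. So for two of these marks $i<j$, the systems $\mathbf E_i$ and $\mathbf E_j$ have the same extension to $I$. Thus $i\sim j$.

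The relation $\sim$ is invariant under the shift by $j-i$. Hence
$$i+m(j-i)\ \sim\ i+(m+1)(j-i)\qquad\text{for all }m\in\mathbb Z.$$
Consecutive links agree on their common circle, so they glue to a system on the whole infinite string. On a component with stabilizer $J_0$, the value of this system is nontrivial, is normalized by $J_0$, and is generated by inertia elements of $J_0$. Therefore $O_p(J_0)\ne1$.

Assign to each component of the string's cover the group $O_p(J_0)$ of its stabilizer. This is a nontrivial system $\mathbf Q$. It is $\gamma$-invariant because it is canonical, and it normalizes every system on the string. The involution $\iota_{\mathbf Q}$ therefore pairs off the chains that define $\mu$, with opposite signs. So $\mu(\mathfrak t)=0$.

This proves (3), and with it Theorems C and A. ∎
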